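# Extremal hypergraphs need not be almost regular

Claude

*Autonomous unpublished manuscript*

**Abstract.** The general criteria for spectral Turán problems of Keevash–Lenz–Mubayi and Zheng–Li–Fan assume a growth condition and deduce that extremal hypergraphs have asymptotically optimal minimum degree. We show that this conclusion is false without such an assumption, for the number of edges as well as for the spectral radius. For every $k\ge3$ there is a single nondegenerate $k$-graph $F$ such that, for infinitely many $n$, every extremal $F$-free $k$-graph has a vertex whose degree is a constant factor below the average. In particular, $\mathrm{ex}(n,F)$ is not smooth. We also prove a structure-preserving reduction from finite forbidden families to single forbidden hypergraphs, and show that no growth condition is needed for finite families that are stable with respect to a pattern.

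## 1. Introduction

For a $k$-graph $H$ put $P_H(x)=k!\sum_{e\in E(H)}\prod_{v\in e}x_v$ and
$$\lambda_\alpha(H)=\max_{\|x\|_\alpha=1}P_H(x)\qquad(1<\alpha\le\infty).$$
Thus $\lambda_\infty(H)=k!\,e(H)$. An $\mathcal F$-free $k$-graph is *$\alpha$-extremal* if it maximises $\lambda_\alpha$ among $\mathcal F$-free $k$-graphs of its order. Suppose that the Turán density $\pi(\mathcal F)$ is positive. A basic step of the stability method is the estimate
$$\delta(H)\ge(\pi(\mathcal F)-o(1))\tbinom{n-1}{k-1}\quad\text{for every $\alpha$-extremal $H$ of order $n$.}\tag{1}$$
For $\alpha=\infty$ it follows from *smoothness* of the Turán function:
$$\mathrm{ex}(n,\mathcal F)-\mathrm{ex}(n-1,\mathcal F)=(\pi(\mathcal F)+o(1))\tbinom{n-1}{k-1}.\tag{2}$$

**Previous results.**

- For graphs and $\alpha=\infty$, (1) is due to Erdős and Simonovits (see [15]).
- Symmetrisation gives (2) when every two vertices of each forbidden hypergraph lie in a common edge (see [9]).
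- Hou, Li, Liu, Yuan and Zhang [8] proved (2) when the extremal hypergraphs are blow-ups of a minimal pattern. They assume a form of smoothness in their density Corrádi–Hajnal theorem.
- Keevash, Lenz and Mubayi [10] derived (1) for finite $\alpha$ from (2) and a second hypothesis. Liu [12] extended this to generalised Turán problems. Zheng, Li and Fan [16] replaced both hypotheses by one growth condition.
- Zheng, Li and Su [17], building on Nikiforov [14], proved (1) unconditionally along an infinite sequence of orders. They also proved it for all large orders when $\mathcal F$ is degree-stable with respect to a pattern.

These results leave open whether (1) and (2) hold for every finite family. We show that both fail in every uniformity $k\ge3$, already for one forbidden hypergraph.

**Theorem 1.** *Let $k\ge3$ and $0<\eta<1$. There are a $k$-graph $F$ without isolated vertices, a constant $0<\varepsilon<\pi(F)$, and $F$-free $k$-graphs $G_s$ of orders $n_s\to\infty$ with the following property. Let $1<\alpha\le\infty$, let $s$ be sufficiently large, and let $n_s<n\le n_s+n_s^{1-\eta}$. Then every $F$-free $k$-graph $H$ of order $n$ with $\delta(H)\ge(\pi(F)-\varepsilon)\binom{n-1}{k-1}$ satisfies $\lambda_\alpha(H)<\lambda_\alpha(G_s)$.*

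For these $n$, adding isolated vertices to $G_s$ beats every $F$-free hypergraph of large minimum degree. Hence every $\alpha$-extremal hypergraph has a vertex of degree less than $(\pi(F)-\varepsilon)\binom{n-1}{k-1}$. Deleting this vertex when $\alpha=\infty$ gives
$$\mathrm{ex}(n,F)-\mathrm{ex}(n-1,F)<(\pi(F)-\varepsilon)\tbinom{n-1}{k-1}.\tag{3}$$
So the conclusions of the criteria in [10, 16] fail for $F$ once their minimum-degree parameter is small.

The length $n_s^{1-\eta}$ cannot be replaced by $\Omega(n_s)$. Indeed, (3) makes the nonincreasing sequence $\mathrm{ex}(n,F)/\binom nk$ drop by at least $\varepsilon k/n$, so the reciprocals of these $n$ have a finite sum.

We first construct a finite family and then apply a general reduction. The *$p$-join* of disjoint $k$-graphs $H_1,\dots,H_p$ is their union together with all $k$-sets that meet each $H_i$ at most once. Put $\kappa_p=p(p-1)\cdots(p-k+1)/p^k$ and $\delta^*(H)=(k-1)!\,\delta(H)/n^{k-1}$, where $n$ is the order of $H$.

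**Theorem 2.** *Let $k\ge3$ and let $\mathcal F$ be a finite nonempty family of $k$-graphs, each having an edge. If $k=3$, assume $\pi(\mathcal F)\ge 299/300$. For every sufficiently large $p$ there is a $k$-graph $F$ without isolated vertices such that:*

1. *every $p$-join of $\mathcal F$-free $k$-graphs is $F$-free;*
2. *every $F$-free $H$ of large order $n$ with $\delta^*(H)\ge\kappa_p+\pi(\mathcal F)p^{1-k}-p^{-k}$ is a spanning subgraph of a $p$-join of $\mathcal F$-free $k$-graphs of orders at most $2n/p$;*
3. *$\pi(F)=\kappa_p+\pi(\mathcal F)p^{1-k}$.*

Finally, counterexamples cannot have a simple structure. Call $\mathcal F$ *pattern-stable* if there is a constant $l$ such that every $\mathcal F$-free $k$-graph with $(\pi(\mathcal F)-o(1))\binom nk$ edges is within $o(n^k)$ edge changes of a *blow-up with at most $l$ parts*. By this we mean a vertex-partitioned $k$-graph in which being an edge depends only on the intersection sizes with the parts.

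**Theorem 3.** *If $\mathcal F$ is finite and pattern-stable with $\pi(\mathcal F)>0$, then (1) holds for every $1<\alpha\le\infty$.*

For finite families, this weakens the degree-stability assumption of [17] to ordinary stability.

**The idea of the construction.** The link of each vertex spells a codeword. Even after a constant fraction of the word is erased, a bounded part of it identifies the vertex. Forbidding two vertices with the same identity therefore prevents approximate cloning. The code is described by a computation tableau inside the hypergraph, and a complete tableau of side $M$ earns extra density of order $M^{-3}$. When the identities run out, it is better to add vertices of low degree than to lose this gain.

The code combines Behrend's convexity idea [3] with Hadamard and long codes, and was suggested by the induced-matching constructions of [5]. Perturbing a complete multipartite hypergraph follows [13]. Li and Liu [11] used tableaux, a marked edge whose gain is absorbed by any defect, and categorical products to prove undecidability results for Turán densities. We use similar devices, but must control the number of vertices that a tableau can support, which densities do not detect.

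## 2. Preliminaries

Write $[n]=\{1,\dots,n\}$ and $\langle n\rangle=\{0,\dots,n-1\}$. Let $\nu$ be the uniform probability measure on $V(H)$, and put $P(H)=P_H(\nu)$. The word *measure* refers to $\nu$. Let $d(v)$ be the probability that $v$ and $k-1$ independent uniform vertices form an edge. Define $d(v,v')$ likewise with $k-2$ random vertices.

For a probability vector $z\in\mathbb R^p$ put $E(z)=k!\sum_{i_1<\dots<i_k}z_{i_1}\cdots z_{i_k}$. The uniform vector is $\mathbf u$, and $\|\cdot\|$ is the Euclidean norm.

We use the local lemma and the bounded differences inequality [1], and the following results.

- **Zykov [18].** In a $K_{p+1}$-free graph with nonnegative vertex weights of sum $w$, the $j$-cliques have total weight at most $\binom pj(w/p)^j$. The weight of a clique is the product of its vertex weights.
- **Andrásfai–Erdős–Sós [2].** A $K_{p+1}$-free graph of order $n$ with minimum degree greater than $(1-\frac3{3p-1})n$ is $p$-partite.
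- **Erdős [4].** A $p$-partite $p$-graph with $\Omega(n^p)$ edges contains, for large $n$, a complete $p$-partite $p$-graph with parts of any fixed size.
- **Removal lemma [6].** If $H$ has $o(n^{|V(F)|})$ copies of $F$, then deleting $o(n^k)$ edges destroys them all.
- **Greenwell–Lovász [7].** Let $p\ge3$, and make two vectors in $[p]^m$ adjacent if they differ in every coordinate. Every proper $p$-colouring of this graph is a coordinate projection followed by a permutation.

**Lemma 4.** *Let $k\ge3$, and let $R$ be a homogeneous polynomial of degree $k$ in $p$ variables. Suppose its coefficients have absolute value at most $C$, each variable occurs in at most $C$ monomials, and all first partial derivatives at $\mathbf u$ are equal. If $\max z_i$ is sufficiently small in terms of $C$ and $k$, then*
$$E(z)+R(z)\le \kappa_p+R(\mathbf u)-\tfrac14\|z-\mathbf u\|^2 .$$

*Proof.* Maclaurin's inequality, comparing degrees $k$ and $2$, gives $E(z)\le\kappa_p(1-\|z-\mathbf u\|^2)$. Also $\kappa_p\ge\frac12$, since $p\ge1/\max z_i$. On the segment from $\mathbf u$ to $z$, the Hessian of $R$ has $O(1)$ nonzero entries per row, each of size $O(\max z_i)$. The linear Taylor term vanishes, so $|R(z)-R(\mathbf u)|\le\frac14\|z-\mathbf u\|^2$. ∎

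**Lemma 5.** *Let $k\ge3$, $p\to\infty$ and $\delta^*(H)\ge1-\binom k2/p-O(p^{-2})$. For a vertex $v$ put $A(v)=\{y:d(v,y)<p^{-1/2}\}$. Then $\nu(A(v))=O(1/p)$.*

*Suppose also that $Z\subseteq V(H)^2$ is a symmetric relation of density at least $(1-o(1))/p$ whose neighbourhoods have measure $O(1/p)$. Let $Y_1,\dots,Y_{k-1}$ be independent uniform vertices. If the probability that $\{v,Y_1,\dots,Y_{k-1}\}$ is an edge with $(Y_i,Y_j)\in Z$ for some $i<j$ is $O(p^{-2})$, then $\nu(A(v))\le(1+o(1))/p$.*

*Proof.* The first claim follows from $1-d(v)\ge\nu(A(v))/2$.

The events $Y_i\in A(v)$ and $(Y_i,Y_j)\in Z$ have pairwise intersections of probability $O(p^{-2})$. Each occurs together with an edge with probability $o(1/p)$. Hence
$$\tbinom k2/p\ge(k-1)\nu(A(v))+\tbinom{k-1}2/p-o(1/p),$$
which gives the second claim. ∎

**Lemma 6.** *Let $1<\alpha<\infty$ and $\pi=\pi(\mathcal F)>0$. Let $H$ be $\mathcal F$-free of order $n\to\infty$, with $\lambda_\alpha(H)\ge(\pi-o(1))n^{k-k/\alpha}$. Scale a nonnegative optimal vector $x$ so that $\mathbb E_\nu x^\alpha=1$. Then $\mathbb E_\nu|x-1|\to0$.*

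*Proof.* Put $\lambda=\lambda_\alpha(H)n^{k/\alpha-k}$ and $\mu=x/\|x\|_1$. Then $\lambda=P_H(\mu)(\mathbb Ex)^k$ and $\mathbb Ex\le1$. The Lagrange equations give $\lambda x_v^{\alpha-1}\le1$, so $\max_v\mu(v)=O(1/n)$.

For fixed $j$, a sample of $j$ vertices from $\mu$ therefore has no repetition with probability $1-o(1)$. This gives $P_H(\mu)\le \mathrm{ex}(j,\mathcal F)/\binom jk+o(1)$. Hence $P_H(\mu)\le\pi+o(1)$ and $\mathbb Ex\to1$. So $\mathbb E[x^\alpha-1-\alpha(x-1)]\to0$, and strict convexity finishes the proof. ∎

## 3. Codes and tableaux

Let $D\ge2$. The *labels* are the $L=D^D$ vectors $a\in\langle D\rangle^D$. Put
$$\hat a=(a_1,\dots,a_D,a_1^2,\dots,a_D^2)\in\mathbb Z_{D^3}^{2D}.$$
The *positions* are the triples $(\xi,j,S)$ with $\xi\in\mathbb Z_{D^3}^{2D}$, $j\in[3]$ and $S\subseteq\langle D\rangle$. Their number $X$ satisfies $L\le X\le L^8$. The *codeword* of $a$ has bit $1$ at $(\xi,j,S)$ exactly when the $j$th base-$D$ digit of $\xi\cdot\hat a$ lies in $S$.

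A *certificate* consists of 72 positions (repetition allowed), a bit for each, and a label $a$, such that no label other than $a$ has a codeword with those bits.

**Lemma 7.** *Every partial binary word $f$ defined on more than $11/12$ of the positions agrees with some certificate whose positions lie in its domain.*

*Proof.* Suppose not. Then any 72 positions in the domain are matched by the codewords of at least two labels. Say that a set of positions *forces* a statement about $a$ if the statement holds whenever the codeword of $a$ matches $f$ there.

Call $\xi$ *intact* if, for each $j$, more than half the positions $(\xi,j,S)$ are in the domain. More than half of all $\xi$ are intact.

Fix an intact $\xi$ and $j\in[3]$. For $0\le i\le D$ choose $S$ such that $f$ is defined at both $(\xi,j,S)$ and $(\xi,j,S\triangle\langle i\rangle)$. These two positions force an answer to the question "is the $j$th digit less than $i$?" The answer is no for $i=0$ and yes for $i=D$. At a change from no to yes, four positions force the digit. Thus 12 positions force $\xi\cdot\hat a$.

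Every $\xi$ is a sum of two intact vectors, so 24 positions force $\xi\cdot\hat a$ to equal some value $\Psi(\xi)$. Since any 72 positions are matched by a codeword, $\Psi$ is additive. For the same reason, its values on the $i$th and $(D+i)$th basis vectors are $a_i$ and $a_i^2$ for some $a_i\in\langle D\rangle$. Hence $\Psi(\xi)=\xi\cdot\hat a$ for one label $a$.

Take $\xi=(-2a,1,\dots,1)$. Any label $a'$ matching the corresponding 24 positions satisfies $\sum_i(a_i'-a_i)^2\equiv0\pmod{D^3}$. This sum is less than $D^3$, so $a'=a$, a contradiction. ∎

At *stage* $s\ge1$ we use $D=2^{2^s}$ and write $L_s,X_s$ for $L,X$. Identify the labels and positions lexicographically with $\langle L_s\rangle$ and $\langle X_s\rangle$.

Fix a deterministic Turing machine with one one-way infinite tape, divided into tracks, that acts as follows on input $1^s$. A subroutine computes the code and all its certificates by exhaustive search, and *displays* the certificates one at a time. To display a certificate means to enter a special state while the tape carries exactly the following marks:

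- for each $i\in[72]$, a mark recording $i$ and the $i$th bit, on the cell numbered by the $i$th position;
- a label mark on the cell numbered by the label.

The subroutine then marks cell $X_s-1$ on a track it never reads, and erases its work.

The main program keeps a *pointer* on another track that the subroutine ignores. It calls the subroutine once with the pointer at each of the cells $0,\dots,X_s-1$, and then halts. All calls take the same time, which lies between $X_s$ and $L_s^{O(1)}$. Moving the pointer takes time $O(X_s)$. We let the head stay still in the first step.

Let $M_s$ be the number of configurations in this run. The *tableau* $T_s:\langle M_s\rangle^2\to\Sigma$ records at $(i,j)$:

- the content of cell $j$ at time $i$, with the state if the head is there;
- whether $i<j$, $i=j$ or $i>j$;
- whether $i$ is the first row, and whether it is the last row.

The finite alphabet $\Sigma$ does not depend on $s$. For an absolute constant $K$,
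$$L_s\le M_s\le L_s^K,\quad\text{and each position carries the pointer in at least }\frac{M_s}{KX_s}\text{ rows}.\tag{4}$$
In particular $M_{s+1}/M_s\to\infty$.

**Lemma 8.** *For each $s_0$ there is $b_0$ with the following property. Let $T:\langle M\rangle^2\to\Sigma$, where $T(0,0)$ says "first row" and $T(i,i)$ says "last row" exactly when $i=M-1$. Suppose that for every $S\subseteq\langle M\rangle$ with $|S|\le b_0$ there are $s\ge s_0$ and $g:S\to\langle M_s\rangle$ such that*
$$g(i+1)\equiv g(i)+1\pmod{M_s},\qquad T(i,j)=T_s(g(i),g(j))$$
*whenever the arguments lie in $S$. Then $T=T_s$ for some $s\ge s_0$.*

*Proof.* By the flags, $g$ sends the first and last indices to the first and last indices. It sends an interior index to an interior index whenever its predecessor is in $S$. So every bounded window of $T$ occurs in some $T_s$ with $s\ge s_0$, touching the same sides of the square.

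The first row therefore starts with the initial state and at least $s_0$ ones, has no one after a blank, and ends in a blank. It is the initial configuration for some $s\ge s_0$. Each later cell follows from the three cells above it by the transition rule. The head never reaches the last column, since it stays still in the first step. Thus $T$ records the run on $1^s$.

The halting state occurs in the last row and in no other, so $M=M_s$. The row flags agree with those on the diagonal, and the comparison flags are correct by induction on $|i-j|$. ∎

## 4. The construction

Fix $k$ and $\eta$, and an integer $t>3K/\eta$. Choose constants in the order
$$r,\quad m,\quad 1/\varepsilon_0,\quad s_0,\quad b,\quad f,$$
each sufficiently large in terms of everything before it. In particular $r\ge10^4$, $r\ge2^t|\Sigma|+3$, and $M_s\ge1/\varepsilon_0$ for all $s\ge s_0$. Put $q=9r^2$ and $\bar z=1/(mq)$.

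### Classes

There are $m$ *blocks*. Each consists of $q$ vertex classes $V_i$, $i\in\mathbb Z_q$; we suppress the block index. The nine *core classes* of a block are $A_j=V_{jr^2}$, $j\in\mathbb Z_9$.

The *out-classes* of $V_i$ are $V_{i+1},\dots,V_{i+4r^2}$. Its *tag classes* are the next $k-3$ classes.

Exactly four out-classes of $V_i$ are core classes. Call them $C_1,C_2,C_3,C_4$ in order. Thus $C_l=A_{j+l}$ when $jr^2\le i<(j+1)r^2$. Name $r-4$ further out-classes $C_5,\dots,C_r$. Divide the remaining out-classes into $r$ groups of $4r-1$ classes, with unions $J_1,\dots,J_r$. These names depend on $i$ and are fixed once and for all.

We distinguish three kinds of $k$-set.

- A *transversal* set has its vertices in distinct classes.
- A *special* set with *source* $x\in V_i$ consists of $x$, two vertices $y,y'$ from the out-classes of $V_i$, and one vertex from each tag class of $V_i$. The source is unique because $4r^2+k-3<q/2$.
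- A set of *bonus type* consists of three vertices of $V_0$ and one vertex from each tag class of $V_0$.

### The models $I_s$

Let $s\ge s_0$. Each class of $I_s$ is a copy of $\langle L_s\rangle^t$. So a vertex is determined by its class and its $t$ labels, and $I_s$ has order $N_s=mqL_s^t$.

Fix a *level* function $\ell:\langle L_s\rangle^t\to\langle M_s\rangle$ whose fibres differ in size by at most one, and use it in every class. For $x\in V_i$ put $\ell^+(x)=\ell(x)+1 \bmod M_s$ if $C_1=A_0$, and $\ell^+(x)=\ell(x)$ otherwise.

Fix an injection $\Sigma\times\{0,1\}^t\to\mathbb Z_{r-3}$. For a vertex $x$ and a level $l$, let $\Delta(x,l)\in\mathbb Z_{r-3}$ encode:

- the symbol $T_s(\ell(x),l)$;
- the bits of the $t$ codewords of $x$ at the position carrying the pointer in row $l$ (zeros if that row has no pointer).

Each $x\in V_i$ colours the vertices $y$ of its out-classes with colours in $[r]$:

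| location of $y$ | colour |
|---|---|
| $J_c$ | $c$ |
| $C_1$ | $1$ if $\ell(y)=\ell^+(x)$, otherwise $3$ |
| $C_2$ | $2$ if $\ell(y)=0$, otherwise $1$ |
| $C_3$ | $3$ if $\ell(y)=0$, otherwise $2$ |
| $C_j$, $4\le j\le r$ | $4+\big((\Delta(x,\ell(y))+j-4)\bmod(r-3)\big)$ |

Each colour is used $4rL_s^t+O(1)$ times by each $x$. In each block, split level $0$ of $V_0$ into three nearly equal sets. The edges of $I_s$ are:

- all transversal sets that are not special;
- the special sets whose source gives $y$ and $y'$ different colours;
- the sets of bonus type that meet all three of these level-$0$ sets.

For a vector $z$ of class weights, let $\omega_i$ be the total weight of the out-classes of $V_i$. Let $\theta_i$ be the product of the weights of its tag classes. Define
$$Q(z)=E(z)+k!\sum_i z_i\theta_i\Big(\frac{r-1}{2r}\,\omega_i^2-\sum_{\{j,j'\}}z_jz_{j'}\Big),\qquad \tau=Q(\mathbf u).$$
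Here $i$ runs over all classes of all blocks, and $\{j,j'\}$ runs over pairs of distinct out-classes of $V_i$. As $m\to\infty$ we have $\tau=1-\binom k2\bar z+O(\bar z^2)$.

The polynomial $Q$ is invariant under rotating a block and under permuting blocks. So Lemma 4 applies, and with $h=z-\mathbf u$,
$$Q(z)\le\tau-\tfrac14\|h\|^2\quad\text{when $\max z_i$ is small in terms of $k$ and $r$.}\tag{5}$$
Counting edges gives, as $s\to\infty$,
$$P(I_s)=\tau+(1+o(1))\beta_s,\qquad \beta_s=\frac{k!\,m\bar z^k}{27M_s^3}.\tag{6}$$

**Let $\mathcal F$ consist of all $k$-graphs with at most $f$ vertices that are not subgraphs of any $I_s$ with $s\ge s_0$.** Every model is $\mathcal F$-free. The family contains the complete $k$-graph on $f$ vertices, and each member has an edge.

**Proposition 9.** *Let $s\to\infty$. Let $H$ be $\mathcal F$-free of order $n\ge N_s/2$ with $\delta^*(H)\ge\tau-\varepsilon_0$. Let $\mu$ be a probability vector on $V(H)$ with $\|\mu-\nu\|_1\le\varepsilon_0$. Then $P_H(\mu)\le\tau+(1+o(1))\beta_s$. If $n>N_s$, then*
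$$P_H(\mu)\le\tau+(1-1/m+o(1))\beta_s .$$

Repeatedly deleting vertices of low degree from extremal hypergraphs yields arbitrarily large $\mathcal F$-free $k$-graphs with $\delta^*\ge\pi(\mathcal F)-o(1)$. So Proposition 9 and (6) imply $\pi(\mathcal F)=\tau$.

## 5. Proof of Proposition 9

### 5.1 Recovering the classes

**Lemma 10.** *The set $V(H)$ has a partition into $mq$ named classes, each of measure within $\bar z/(200k)$ of $\bar z$, such that:*

**(Loc)** *every subgraph with at most $b$ vertices has a class-preserving embedding into a model.*

*Proof.* First let $G$ be a subgraph of a model with $\delta^*(G)\ge\tau-2\varepsilon_0$, and let $z$ be its vector of class measures. In this proof asymptotics are for $m\to\infty$.

Edges inside one class occur only for $k=3$, and they form a tripartite $3$-graph. Hence $\frac79\sum z_i^k\le1-P(G)=o(1)$, and (5) applies.

For each source, the pairs $yy'$ of its special edges form an $r$-partite graph. So $P(G)\le Q(z)+k!\sum z_0^3$, where the sum is over the blocks. Therefore
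$$\tfrac14\|h\|^2\le2\varepsilon_0+4k!\,\bar z^2/q+o(\|h\|^2).$$
Since $r$ is large, $\|h\|\le\bar z/(400k)$.

An edge with two vertices in one class lies within one block. Thus Lemma 5 applies with $p=mq$ and with $Z$ the relation of lying in the same class. The set $A(v)$ contains the class of $v$ and has measure at most $(1+o(1))\bar z$. Consequently, $v$ and $v'$ share a class exactly when $\nu(A(v)\cap A(v'))\ge\bar z/2$. So the unnamed partition of $G$ does not depend on its embedding in a model.

Now call $S\subseteq V(H)$ *dense* if $\delta^*(H[S])\ge\tau-2\varepsilon_0$. Take $f_0$ large and $f=3f_0$. By bounded differences, any set of at most $b\,(mq)!$ vertices, completed at random to an $f_0$-set, is dense with probability at least $2/3$.

The union of any three dense $f_0$-sets embeds in a model. So their partitions are restrictions of a common partition. It follows that sharing a class in a dense $f_0$-set is independent of that set, and defines an equivalence relation on $V(H)$ with $mq$ classes. Some random $f_0$-set is dense and also approximates all class measures to within $\varepsilon_0$. This gives the stated class measures.

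Suppose each of the $(mq)!$ namings of the classes violated (Loc). Choose a violating set for each naming, and extend their union to a dense $f_0$-set. An embedding of this set supplies a naming that works for all the chosen sets, a contradiction. ∎

Call a probability vector on $V(H)$ *balanced* if every class has weight within $\bar z/(100k)$ of $\bar z$. Every probability vector within $\ell_1$-distance $3\varepsilon_0$ of $\nu$ is balanced. In Sections 5.2 and 5.3, $\mu$ is an arbitrary balanced vector with class weights $z=\mathbf u+h$.

### 5.2 Reading colours

By (Loc), every edge of $H$ is transversal, special or of bonus type. For $x\in V_i$, let $G_x$ be the graph of pairs $yy'$ that occur in special edges of $H$ with source $x$.

We say that $x$ *reads colour $c$ at $y$* in either of two cases: $y\in J_c$; or $y\in C_1\cup\dots\cup C_r$ and $y$ has a $G_x$-neighbour in $J_{c'}$ for every $c'\ne c$.

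A reading has a witness with at most $rk$ vertices. In any class-preserving embedding of the witness, $x$ gives $y$ colour $c$. *Whenever we apply (Loc), we include the witnesses of all facts being used.*

It follows that $x$ reads at most one colour at $y$, and that vertices read with the same colour are nonadjacent in $G_x$. If $x$ reads no colour at a vertex $y$ of an out-class, we call $(x,y)$ *unreadable*. Then $y$ has no $G_x$-neighbour in at least two of the sets $J_c$.

Let $p_c(x)$ be the weight of the vertices read with colour $c$, and let $u(x)$ be the weight of the unreadable ones. Put
$$\phi(x)=\frac12\sum_{c=1}^r\Big(p_c(x)-\frac{\omega_i}r\Big)^2+r\bar z\,u(x).$$
Write $\omega=\omega_i$, $u=u(x)$ and $j_*=\min_c\mu(J_c)$. The edges of $G_x$ have total weight at most
$$\frac{(\omega-u)^2-\sum p_c^2}2+u(\omega-2j_*)
=\frac{r-1}{2r}\omega^2-\frac12\sum_c\Big(p_c-\frac\omega r\Big)^2-u\Big(2j_*-\frac\omega r-\frac u2\Big).$$
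Here $j_*\ge0.99(4r-1)\bar z$, $\omega/r\le4.04r\bar z$ and $u\le1.01r\bar z$. So this weight is at most $\frac{r-1}{2r}\omega^2-\phi(x)$.

Let $U_j$ be the set of vertices $y\in A_j$ that are *witnessed to have level $0$* in one of the following ways:

- some $x$ with $C_2=A_j$ reads colour $2$ at $y$;
- some $x$ with $C_3=A_j$ reads colour $3$ at $y$;
- $j=0$ and $y$ lies in an edge of bonus type.

Put $w_j=\mu(U_j)$ and $w=w_0$. The pairs in $U_0$ covered by edges of bonus type form a $K_4$-free graph, by (Loc). By Zykov's theorem these edges have total weight at most $\theta_0w^3/27$. Together with (5), this yields
$$P_H(\mu)\le\tau+\sum_B\Phi_B(\mu),\qquad
\Phi_B(\mu)=k!\Big(\frac{\theta_0w^3}{27}-\sum_{i\in\mathbb Z_q}\theta_i\int_{V_i}\phi\,d\mu\Big)-\frac{\|h_B\|^2}4.\tag{7}$$
Here $B$ runs over the blocks, and $h_B$ is the restriction of $h$ to $B$.

### 5.3 A block with positive gain contains a tableau

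Let $R(x)$ be the set of vertices of $C_1$ at which $x$ reads colour $1$. In the rest of Section 5, implied constants may depend on $k,r,m$, but not on $\varepsilon_0$ or $s_0$.

**Lemma 11.** *Suppose $\Phi_B(\mu)>0$. Then there are a stage $\sigma\ge s_0$ and, with $M=M_\sigma$, vertices $x_j\in A_{j\bmod9}$ of $B$ for $-1\le j<9M$, such that:*

1. *$x_j\in R(x_{j-1})$ for $0\le j<9M$, and these sets $R(x_{j-1})$ are disjoint and have weight at least $\bar z/(16M)$;*
2. *for all $l,l'\in\langle M\rangle$, the vertex $x_{9l}$ reads at $x_{9l'+4}$ a colour encoding the symbol $T_\sigma(l,l')$;*
3. *$w=O(1/M)$ and $\Phi_B(\mu)\le(1+O(M^{-1/2}))\beta_\sigma/m$.*

*Proof.* **Step 1: most sets $R(x)$ have weight close to $w$.** We have $0<w\le2\bar z$ and $\theta_0/\theta_i\le27/26$. So, integrating over $B$,
$$\int\phi\,d\mu\le\frac{w^3}{26},\qquad \int u\,d\mu\le\frac{w^2}{13r},\qquad\|h_B\|^2\le k!\,w^3.\tag{8}$$
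Put $\psi=\sqrt{2.1\phi}$ and $\zeta=w^{3/2}/(r\sqrt{\bar z})$. Then $\int\psi^2d\mu\le w^3/12$ and $\zeta\le2w/r$. Since $m$ is large, also $8r\|h_B\|\le\zeta$.

Let $x\in V_i$, where $jr^2\le i<(j+1)r^2$. By (Loc), a readable vertex of $C_2$ has colour $2$ if it lies in $U_{j+2}$, and colour $1$ otherwise. The analogous statement holds for $C_3$. Let $u'$ be the unreadable weight in $C_2\cup C_3$. Up to errors of at most $u'$,
$$p_1(x)=\mu(J_1)+\mu(C_2)+\mu(R(x))-w_{j+2},\qquad p_2(x)=\mu(J_2)+\mu(C_3)+w_{j+2}-w_{j+3}.$$
In each formula the sum of the first two terms is within $8r\|h_B\|$ of $\omega_i/r$.

Since $u'\le3\bar z$, we have $r\bar z\,u(x)\ge ru'^2/3$. Cauchy–Schwarz then gives
$$\big(|p_c(x)-\omega_i/r|+u'\big)^2\le(2+3/r)\phi(x)\le\psi(x)^2 .$$
Hence both $|\mu(R(x))-w_{j+2}|$ and $|w_{j+2}-w_{j+3}|$ are at most $\psi(x)+\zeta$.

The $r^2$ classes belonging to a given $j$ have total weight at least $r^2\bar z/2$. So they contain a vertex with $\psi\le\zeta$. Thus consecutive $w_j$ differ by at most $2\zeta$, and for every $x$ in $B$,
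$$|\mu(R(x))-w|\le\psi(x)+9\zeta,\qquad\text{where }9\zeta\le w/100.\tag{9}$$

Call $x$ *good* if $\psi(x)\le2w/3$. The other vertices have total weight at most $3w/16$. If $x$ is good, then $w/4\le\mu(R(x))\le2w$, and the good vertices of $R(x)$ have weight at least $(\frac13-\frac1{100}-\frac3{16})w\ge w/8$.

**Step 2: a random walk.** Fix a good vertex $x_{-1}\in A_8$. For $j\ge0$, choose $x_j$ from $\mu$ conditioned on the good vertices of $R(x_{j-1})$. *Lap $l$* consists of $x_{9l},\dots,x_{9l+8}$.

Let $T(l,l')$ be the symbol read by $x_{9l}$ at $x_{9l'+4}$, if this pair is readable. Call lap $l$ *terminal* if $T(l,l)$ says "last row". At the end of a lap, stop with *failure* if some $T(l,l')$ among the completed laps is undefined. Otherwise, stop with *success* if two laps are terminal.

Apply (Loc) to boundedly many laps together with the vertices preceding them. We obtain a model $I_{s'}$ in which all vertices of lap $l$ have one level $g(l)$, and
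$$g(l+1)\equiv g(l)+1\pmod{M_{s'}},\qquad T(l,l')=T_{s'}(g(l),g(l')).\tag{10}$$
If $x_j$ is in lap $l$, then any vertex of $R(x_{j-1})$ included in the embedding also has level $g(l)$.

A *run* is an interval of laps on which $T$ is defined and in which no lap, except possibly the last, is terminal. By (10) and induction on $l'-l$, the symbol $T(l,l')$ says "$<$" whenever $l<l'$ lie in one run. Such laps receive different levels in every embedding. Hence the sets $R(x_{j-1})$ are disjoint within a run.

At any time, the laps before the current one form at most two runs. So each vertex belongs to at most three of the sets $R(x_{j-1})$ from which the walk draws. In particular, the walk stops. It also follows that, given any history, the expected number of later visits to $y$ is at most $24\mu(y)/w$.

Two distinct vertices $x,y$ are therefore both visited with probability at most $2\cdot24^2\mu(x)\mu(y)/w^2$. By (8), failure has probability at most $1152/(13r)<1/4$. Moreover, $\mathbb E\sum_{j\ge0}\psi(x_j)^2\le2w^2$. So some successful walk satisfies
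$$\sum_{j\ge0}\psi(x_j)^2\le4w^2.\tag{11}$$

Keep the $M$ laps after its first terminal lap, together with the vertex preceding them. Renumber these laps from $0$. They form a run, and $T(0,0)$ says "first row" by (10). Lemma 8 gives $T=T_\sigma$ and $M=M_\sigma$ for some $\sigma\ge s_0$. This proves part 2.

**Step 3: the value of $w$.** Suppose $y\in A_4$ is readable from every $x_{9l}$ and every $x_{9l+3}$. The symbol read by $x_{9l}$ at $y$ compares the level of lap $l$ with the level of $y$. By (Loc), the comparison is "$\le$" for $l=0$ and "$\ge$" for $l=M-1$, and it cannot change from "$<$" to "$>$" in one step. So it is "$=$" for some $l$. Then (Loc) gives $y\in R(x_{9l+3})$.

By (11), the remaining vertices of $A_4$ have weight at most $\sum_{j\ge0}u(x_j)\le2w^2/(r\bar z)\le8\bar z/r$. Therefore $2wM\ge\bar z/2$, which completes part 1.

Disjointness gives $Mw/4\le2\bar z$, so $w=O(1/M)$. Now (9), (11) and Cauchy–Schwarz give
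$$\bar z+\|h_B\|\ge\mu(A_1)\ge\sum_l\mu(R(x_{9l}))\ge M(w-9\zeta)-2w\sqrt M=Mw\big(1-O(M^{-1/2})\big).$$
Since $\|h_B\|=O(M^{-3/2})$, we get $\theta_0w^3\le(1+O(M^{-1/2}))\bar z^k/M^3$. Part 3 follows from the definition of $\Phi_B$. ∎

### 5.4 A tableau supports a bounded number of vertices

Now let $\mu$ be as in Proposition 9. We may assume $P_H(\mu)\ge\tau$.

**Lemma 12.** *If $\Phi_B(\mu)>0$ and $\sigma$ is as in Lemma 11, then each class of $B$ has at most $L_\sigma^t$ vertices.*

*Proof.* We first show that $u(v)=O(\varepsilon_0)$ for *every* vertex $v$ of $B$. The vector $\mu'=(1-\varepsilon_0)\mu+\varepsilon_0\mathbf 1_v$ is balanced. The $\mu$-weighted version of $d(v)$ is at least $\tau-k\varepsilon_0$. Since $P_H$ is multilinear,
$$P_H(\mu')\ge(1-\varepsilon_0)^k\tau+k\varepsilon_0(1-\varepsilon_0)^{k-1}(\tau-k\varepsilon_0)=\tau-O(\varepsilon_0^2).$$

All tableaux in use have side at least $1/\varepsilon_0$. So Lemma 11, applied to $\mu'$, gives $\Phi_{B'}(\mu')\le O(\varepsilon_0^3)$ for every block $B'$. In $B$ we have $\mu'(U_0)\le w+\varepsilon_0=O(\varepsilon_0)$. Keeping only the penalty at $v$ gives
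$$\Phi_B(\mu')\le O(\varepsilon_0^3)-\Omega(\varepsilon_0u(v)).$$
Now (7) implies $u(v)=O(\varepsilon_0)$.

Let $A_j$, with $0\le j\le8$, be the class $C_4$ for $v$. Say that $v$ *sees row $l$* if it reads a colour at some vertex of $R(x_{9l+j-1})$. By Lemma 11(1), $v$ sees all but $O(\varepsilon_0)M$ rows. By (4), more than $11/12$ of the positions carry the pointer in a row seen by $v$.

For each such position, fix one such row and one reading. The bits in these readings define $t$ partial words. Choose a certificate for each word by Lemma 7, and let $a_1(v),\dots,a_t(v)$ be their labels.

Suppose distinct vertices $v,v'$ of one class have $a_i(v)=a_i(v')=a_i$ for all $i\in[t]$. For each of their $2t$ certificates, choose a row of $T_\sigma$ displaying it. Apply (Loc) to:

- $v$, $v'$ and the readings used by their certificates;
- the laps numbered by the positions in these certificates and by the rows of these readings;
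- the laps numbered by the display rows, by the head columns in those rows, and by $a_1,\dots,a_t$.

This is a bounded configuration, so we obtain a model $I_{s'}$ and a map $g$ as in (10).

If row $l$ of $T_\sigma$ has its pointer at $l'$, then row $g(l)$ of $T_{s'}$ has its pointer at $g(l')$. So the bit of the $i$th partial word of $v$ at a certificate position $l'$ is the bit at $g(l')$ of the $i$th codeword of the image of $v$. The image of the corresponding display row displays a certificate of stage $s'$ with exactly these positions and bits, and with label $g(a_i)$.

Hence the $i$th label of the image of $v$ is $g(a_i)$. The same holds for $v'$. The two images have the same class and the same labels, so they coincide. This contradicts the injectivity of the embedding. ∎

*Proof of Proposition 9.* If $n\ge N_s/2$, every class has more than $L_{s-1}^t$ vertices. So each block with $\Phi_B(\mu)>0$ has $\sigma\ge s$, and contributes at most $(1+o(1))\beta_s/m$ to (7).

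If $n>N_s$, some class has more than $L_s^t$ vertices. Its block has $\Phi_B(\mu)\le0$ or $\sigma>s$, and so contributes at most $o(\beta_s)$. ∎

## 6. Proof of Theorem 2

In this section $\mathcal F$ is any family as in Theorem 2. Put $\pi=\pi(\mathcal F)$ and $\gamma=1/(100k)$. Asymptotic notation in $p$ refers to $p\to\infty$, with constants depending only on $\mathcal F$. The order $n$ is always large in terms of $p$.

### 6.1 The hypergraph $F$

The *connector* $F_0$ has vertices $v_0,\dots,v_4$, of which $v_0,v_1$ are its *roots*. For $i=1,2,3$ it has an edge $e_i$ consisting of $v_{i-1},v_i,v_{i+1}$ and $k-3$ new vertices. It also has a complete $k$-graph on $v_3,v_4$ and further new vertices, large enough to contain a member of $\mathcal F$.

In a $p$-join, an edge with two vertices in one part lies inside that part. So if the parts are $\mathcal F$-free, the roots of any connector lie in different parts.

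List the following vertex-disjoint *obstructions* $F_0,\dots,F_h$. Each has a set of *terminals*, coloured by a map $\chi$ into $[k]$.

- The connector $F_0$, with its roots as terminals and $\chi\equiv1$.
- Each member of $\mathcal F$, with all vertices as terminals and $\chi\equiv1$.
- A single edge with all vertices as terminals, once for each $\chi$ that is neither constant nor injective.

Let $c$ be the total number of vertices in the obstructions. Number these vertices by a bijection $\iota$ onto $\{k+1,\dots,k+c\}$.

Let $\Gamma$ be the graph on $[p]^{\{0,\dots,h\}}$ in which vectors are adjacent if they differ in every coordinate. For a terminal $y$ of $F_j$, consider the vector with $j$th coordinate $\chi(y)$ and all other coordinates $\iota(y)$. Form $\Gamma^+$ by adding each terminal to $\Gamma$ and making it adjacent to all $\Gamma$-neighbours of its vector.

The $k$-graph $F$ consists of the obstructions together with one new connector rooted at each edge of $\Gamma^+$. It has no isolated vertices.

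A copy of $F$ in a $p$-join of $\mathcal F$-free $k$-graphs would properly $p$-colour $\Gamma^+$. By Greenwell–Lovász, after renaming colours, the colouring of $\Gamma$ is the projection to some coordinate $j$. The terminals of $F_j$ are then coloured by $\chi$, which is impossible in such a join. This proves part 1.

For later use, let $\chi_j$ colour $\Gamma$ by coordinate $j$, the terminals of $F_j$ by $\chi$, and the vertices of the other obstructions by $\iota$. This colouring is proper on $\Gamma^+$.

### 6.2 An approximate partition

Let $H$ be as in part 2. By Erdős's theorem, each homomorphic image of $F$ has density tending to zero in $H$ as $n\to\infty$. Apply the removal lemma, and delete the $o(n)$ vertices that lose many edges. We obtain $H'\subseteq H$ that receives no homomorphism from $F$ and has $\delta^*(H')\ge\kappa_p+\pi p^{1-k}-2p^{-k}$.

Call a pair *joined in $H'$* if its codegree $d$ in $H'$ is at least $p^{-1/2}$. Call it *joined in $H$* if its codegree in $H$ is at least $p^{-1/2}/2$. The first property implies the second. By Lemma 5, in either hypergraph each vertex is joined to all but measure $O(1/p)$ of the vertices.

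A *kernel* is a $c$-set that spans a complete $k$-graph and has all its pairs joined. Random $c$ vertices form a kernel with probability $1-O(1/p)$.

**Extension property.** Let $i\in\{0,1,2\}$. Suppose the roots and $e_1,\dots,e_i$ have been mapped, and $v_iv_{i+1}$ is mapped to a joined pair. Then the map extends to $F_0$, using distinct new vertices outside any given bounded set.

To see this, choose the remaining vertices at random. The set $e_{i+1}$ becomes an edge with probability at least $p^{-1/2}/2$. Every other remaining edge has at most one prescribed vertex, so it fails with probability $O(1/p)$.

We work in $H'$ for the rest of this subsection. Let $G$ be the graph of pairs that lie in an edge containing a joined pair. Every ordered edge of $G$ is the image of $(v_0,v_1)$ under a homomorphism from $F_0$. Indeed, let $e$ be a witnessing edge. Its joined pair can be named $v_0v_1$, or $v_1v_2$, or, if it avoids $v_1$, $v_2v_3$ with $v_2\ne v_0$. Map the preceding edges $e_i$ onto $e$ and use the extension property.

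It follows that **no $K_{p+1}$ in $G$ contains a kernel**. Otherwise, take $\chi_0$ and recolour one root of the obstruction $F_0$ with $p+1$. Map the colours to the clique, sending $k+1,\dots,k+c$ to the kernel. This extends to a homomorphism from $F$ to $H'$.

The common $G$-neighbourhood of a kernel is therefore $K_p$-free, and it has measure $1-O(1/p)$. By Turán's theorem, the relation $Z$ of nonadjacency in $G$ has density at least $(1-o(1))/p$. An edge of $H'$ containing a $Z$-pair has no joined pair at all. So Lemma 5 gives
$$\nu(A(v))\le(1+o(1))/p\quad\text{for all }v\in V(H').\tag{12}$$

Next, $G$ is $K_{p+1}$-free. Given a copy of $K_{p+1}$, (12) and Markov's inequality show that the vertices with at most one non-neighbour in it have measure at least $1/3$. These vertices contain a kernel disjoint from the clique. Exchanging this kernel for at most $c$ clique vertices gives a $K_{p+1}$ containing a kernel, a contradiction.

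Suppose the $G$-non-neighbours of $v$ have measure $1/p+a$ with $a\ge0$. By Zykov's theorem, the edges at $v$ that are cliques of $G$ contribute at most
$$\kappa_p\Big(1-\frac a{1-1/p}\Big)^{k-1}\le\kappa_p(1-a)\tag{13}$$
to $d(v)$. The other edges contribute at most $\nu(A(v))^{k-1}\le(1+o(1))p^{1-k}$. Thus $\kappa_pa\le(1-\pi+o(1))p^{1-k}$, and so $a\le3\gamma/p^2$. This is the only use of the assumption on $\pi$ when $k=3$.

By Andrásfai–Erdős–Sós, $G$ has a partition into independent sets $V_1,\dots,V_p$. Their measures satisfy
$$(1-3\gamma)/p\le z_i\le1/p+3\gamma/p^2.$$
The *defect* of $v\in V_i$ is the measure of the vertices outside $V_i$ that are not joined to $v$. Since $V_i\subseteq A(v)$, the defect is at most
$$(1+o(1))/p-z_i.\tag{14}$$
So all defects are less than $4\gamma/p$, and their average is $o(1/p)$.

### 6.3 The exact partition

We now work in $H$. The preceding estimates change only by terms tending to zero as $n\to\infty$.

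**Claim.** *Let $\rho$ be a permutation of $[p]$, and suppose $H$ contains a copy of an obstruction $F_j$. Let $W_l$ be the set of vertices of $V_l$ joined to every terminal $y$ with $\rho(\chi(y))\ne l$. Then some $W_l$ has measure less than $30\gamma/p$.*

*Proof.* Suppose not. The union of the $W_l$ has measure $1-O(1/p)$. With probability $1-o(1)$, random $c$ vertices form a kernel, lie in distinct sets $W_l$ with $l\notin\rho([k])$, and have total defect $o(1/p)$.

Fix such a kernel. In each remaining $W_l$ choose $\lceil29\gamma n/p\rceil$ vertices joined to the whole kernel. Each of these is unjoined to at most $4\gamma n/p$ vertices of the other chosen sets. Since $29>8e$, the local lemma shows that a random transversal of the chosen sets is pairwise joined with probability at least $e^{-p}$.

Thus $\Omega(n^p)$ transversals of $W_1,\dots,W_p$ are pairwise joined and have a kernel in the same $c$ parts. Erdős's theorem gives arbitrarily large sets $W_l'\subseteq W_l$ all of whose transversals have these properties. Change $\rho$ outside $[k]$ so that it sends $k+1,\dots,k+c$ to the kernel parts.

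Use the given copy of $F_j$, and place the vertices of $\Gamma$ and of the other obstructions injectively in the sets $W'_l$ according to $\rho\circ\chi_j$. All edges of $\Gamma^+$ become joined pairs. Adding their connectors one at a time gives a copy of $F$, a contradiction. ∎

We apply the Claim four times.

*First, every vertex of $H$ has few unjoined vertices.* By the Claim and the defect bound, no connector has both roots in one $V_i$. So if an edge contains a vertex $v$ and two other vertices of one $V_i$, the extension property shows that neither of them is joined to $v$. Apply Lemma 5 with $Z=\bigcup V_i^2$. Every vertex of $H$ is then unjoined to measure at most $(1+o(1))/p$.

*Second, the deleted vertices can be assigned to parts.* Suppose $v$ is joined to measure at least $40\gamma/p$ in every part. Then a connector rooted at $v$ and a joined vertex of $V_1$ contradicts the Claim. So we may assign each $v\notin V(H')$ to a part in which it is joined to measure less than $40\gamma/p$. All vertices now have defect at most $44\gamma/p$.

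*Third, every edge lies in one part or meets $k$ different parts.* Any other edge is an obstruction. It contradicts the Claim because $1-4\gamma-44k\gamma>30\gamma$. In particular, pairs inside a part are unjoined, so (14) holds for every vertex of $H$.

*Fourth, all parts are $\mathcal F$-free.* By (14) and the Claim, this holds for each part with $z_i\ge(1-\frac1{2c})/p$. In particular it holds for the largest part, whose measure we write as $1/p+a$. By the definition of $\pi$ and the bound (13), this part has a vertex with
$$d(v)\le\kappa_p(1-a)+(\pi+o(1))p^{1-k}.$$
The minimum degree assumption gives $a=o(p^{-2})$. So every part has measure at least $(1-o(1))/p$, and is therefore $\mathcal F$-free.

This proves part 2. For part 3, balanced joins give the lower bound. For the upper bound, take large $F$-free $k$-graphs with $\delta^*\to\pi(F)$. Apply part 2, and then Lemma 4 with $R(z)=\pi\sum z_i^k$. ∎

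## 7. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** Apply Theorem 2 to the family $\mathcal F$ of Section 4. This is allowed because $\pi(\mathcal F)=\tau$ is close to $1$. Fix a large $p$ and the resulting $F$, so that $\pi(F)=\kappa_p+\tau p^{1-k}$. Choose $\varepsilon$ small in terms of all previous constants. Asymptotics now refer to $s\to\infty$.

Let $G_s$ be the $p$-join of $p$ copies of $I_s$. It is $F$-free and has order $n_s=pN_s$. By (4) and $t>3K/\eta$, we have $n_s^{-\eta}=o(\beta_s)$. So for $n$ in the stated range, the constant vector and (6) give
$$\lambda_\alpha(G_s)\ge\big(\pi(F)+(1-o(1))p^{1-k}\beta_s\big)\,n^{k-k/\alpha}.\tag{15}$$

Suppose $H$ satisfies the hypotheses of Theorem 1 and $\lambda_\alpha(H)\ge\lambda_\alpha(G_s)$. By Theorem 2, $H$ is contained in the join of $\mathcal F$-free induced subgraphs $H_1,\dots,H_p$. By Lemma 4 their measures are $1/p+O(\sqrt\varepsilon)$. Subtracting the possible crossing edges from the degrees gives
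$$\delta^*(H_i)\ge\tau-O(\sqrt\varepsilon)\ge\tau-\varepsilon_0.$$
Each $H_i$ has at least $N_s/2$ vertices. One of them, say $H_1$, has more than $N_s$.

Let $\mu$ be a nonnegative optimal vector for $\lambda_\alpha(H)$, scaled to have sum $1$. For $\alpha=\infty$ take $\mu=\nu$. Lemma 6 gives $\|\mu-\nu\|_1\to0$, and Hölder's inequality gives $\lambda_\alpha(H)\le P_H(\mu)n^{k-k/\alpha}$.

Put $z_i=\mu(V(H_i))$. Apply Proposition 9 to the normalised restriction of $\mu$ to each $H_i$, and then apply Lemma 4:
$$P_H(\mu)\le\pi(F)-\tfrac14\|z-\mathbf u\|^2+\beta_s\Big(\sum_iz_i^k-\frac{z_1^k}m+o(1)\Big).$$
By (15), $P_H(\mu)\ge\pi(F)$, so $z\to\mathbf u$. Therefore
$$P_H(\mu)\le\pi(F)+\Big(1-\frac1{mp}+o(1)\Big)p^{1-k}\beta_s .$$
This contradicts (15). ∎

**Proof of Theorem 3.** Let $\pi=\pi(\mathcal F)$, let $H$ be $\alpha$-extremal, and let $x$ be as in Lemma 6. For $\alpha=\infty$ take $x\equiv1$. Since $\mathbb E|x-1|\to0$, weighting by $x$ changes the normalised degrees of any $k$-graph on $V(H)$ by $o(1)$. In particular $P(H)=\pi+o(1)$, so $H$ is within $o(n^k)$ edge changes of a blow-up with boundedly many parts.

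Fix $0<\epsilon<\pi$ and a vertex $v$. Let $j$ be the largest order of a member of $\mathcal F$. The vertices $y$ with $d(y)\ge\pi-\epsilon$ have measure at least $\epsilon-o(1)$. All but $o(n)$ vertices have links within $o(n^{k-1})$ changes of their links in the blow-up. So some part contains vertices $y_1,\dots,y_j\ne v$ whose common link has density at least $\pi-\epsilon-o(1)$.

Form $H'$ by replacing the link of $v$ with the members of this common link that avoid $v$. Then $H'$ is $\mathcal F$-free. Indeed, a forbidden copy through $v$ omits some $y_i$, and replacing $v$ by $y_i$ gives a copy in $H$.

If $x_v=0$, then $x$ is also optimal for $H'$. This violates the Lagrange equation at $v$, because $v$ has positive weighted degree in $H'$. Hence $x_v>0$. By extremality, the weighted degree of $v$ in $H$ is at least its weighted degree in $H'$. Thus $d(v)\ge\pi-\epsilon-o(1)$, as required. ∎
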